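\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cyl}{\mathcal{C}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

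\begin{document}
\title[Non-uniqueness for the flat vortex sheet]{Non-uniqueness for the flat vortex sheet among 2D Euler flows with nonnegative vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible 2D Euler equations with the periodic flat vortex sheet as initial data. We prove that the stationary solution is not the only one in Delort's class, that is, among weak solutions whose vorticity is a nonnegative bounded measure at all times. We construct an unforced solution in this class whose vorticity leaves the initial line at once, at a linear rate, and is carried for $t>0$ by a compact set of arbitrarily small Hausdorff dimension. The velocity is strongly continuous in time, and the kinetic energy is strictly below its initial value at every positive time. The proof rests on the weak vorticity formulation, which does not detect a suitable steering of very small clusters of point vortices. We show that a resonance in the motion of three equal vortices passes such a steering up through arbitrarily many nested scales, with uniform estimates, and we use it to drive an infinite sequence of vortex mergers. We do not show that the solution is a limit of smooth or viscous unforced flows.
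\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When two parallel streams of ideal fluid slide past each other at constant speeds, the vorticity is spread uniformly on the line between them. This is the flat vortex sheet. It is a stationary weak solution of the Euler equations and the basic example of the Kelvin--Helmholtz instability. Real shear layers do not stay flat: they roll up into vortices, which merge repeatedly, and the layer thickens \cite{WB}. Since short waves grow arbitrarily fast, one may ask whether the Euler equations allow this to happen starting from the exactly flat sheet, with no perturbation.

The natural setting for the question comes from Delort's theorem \cite{Delort}. If the initial velocity has locally finite energy and its vorticity is a nonnegative bounded measure, there is a global weak solution with the same two properties. Solutions in this class also arise from vanishing viscosity \cite{Majda} and from vortex methods \cite{LiuXin,Schochet96}. Whether a vortex sheet determines its evolution within Delort's class has been a long-standing question. Numerical evidence of non-uniqueness for various sheets was given in \cite{Pullin,LLNZ}. For flat sheets see \cite{TBM} and the work of Lanthaler and Mishra \cite{LM}, where the question is raised explicitly.

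Two lines of rigorous work come close to it. The first is convex integration. Sz\'ekelyhidi \cite{Sz} constructed infinitely many solutions which start from the flat sheet and satisfy the energy inequality; see \cite{MS,GK} for extensions. These solutions come with no bound on the vorticity as a measure. The scheme of Bru\`e, Colombo and Kumar \cite{BCK} does give integrable vorticity, and Li \cite{Li} has adapted it to general compactly supported vortex sheet data. Its building blocks are dipoles, and it gives no control of the sign. The sign is a serious restriction here. By Delort's argument, weak limits of solutions with bounds on the energy and on the mass of a nonnegative vorticity are again solutions, so the flexibility behind convex integration is absent.

The second line starts from Vishik's examples for the forced equation \cite{Vishik}. Very recently the force was removed by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, who prove non-uniqueness with vorticity in $L^p$. The datum in \cite{Coi} is nonnegative, so it is known that \emph{some} data have several solutions in Delort's class. In these works the initial vorticity is designed for the purpose, with an infinite sequence of unstable structures built into it, and it is not a sheet. We also mention the bursts of point vortices of Grotto and Pappalettera \cite{GP}, which involve both signs and infinite energy.

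In this article we answer the question for the flat sheet itself. Our main result, Theorem \ref{main}, gives a global, unforced, horizontally periodic weak solution which starts from the flat sheet and whose vorticity is a nonnegative measure of constant mass. For $0<t\leq1$ the whole vorticity lies at distance comparable to $t$ from the initial line, and the kinetic energy has dropped by at least a constant times $t$. Thus the sign condition and the energy inequality together do not single out the stationary solution.

The idea we start from is the weak vorticity formulation. It is due to Delort and Schochet \cite{Delort,Schochet95}, and we use it in the form given by Iftimie, Lopes Filho, Nussenzveig Lopes and Sueur \cite{ILNS} for domains which are not simply connected. Inside a cluster of vortices of mass $m$ and size $\rho$ the velocities are of order $m/\rho$. Since they sum to zero, their contribution to the weak formulation is only $O(m^2)$, whatever $\rho$ is. Our first observation is that the same holds for any \emph{artificial} velocities of this size which sum to zero. We may therefore approximate the sheet by point vortices, group them into triples, and steer each triple from within. The steering leaves no force in the limit.

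The difficulty is to make this steering matter at large scales. A cluster acts on its neighbors as a point vortex, up to a correction given by its quadrupole moment \cite{MZS,MP}. A small positive cluster spins fast, and this correction normally averages out. There is, however, a resonant motion of three equal vortices whose quadrupole has nonzero mean. The direction of the mean obeys a pendulum equation, as in spin-orbit resonance \cite{GoP}. We prove that a resonant triple can produce a prescribed mean quadrupole as soon as its three members can, with no loss in the constants. This gives control at every level of a nested family of triples, and we use it to make a periodic row of such objects assemble a copy of itself three times larger. Quadrupole coupling between scales also drives the cascades in \cite{Choi,HQSZ1}, where it triggers an instability already present in the data. The idea of a flow which builds a rescaled copy of itself was put forward, in connection with blow-up, by Tao \cite{Tao}.

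Section 2 sets up the weak vorticity formulation on a cylinder. Section 3 collects the facts we need about three point vortices. In Section 4 we show how control passes from one scale to the next, and in Section 5 we carry out one merger. Section 6 contains the statement and proof of the main theorem, and Section 7 discusses its limitations and some open problems. The computations on three vortices are in the Appendix.

\section{Velocity, vorticity and circulation on the cylinder}

We identify points and vectors of $\R^2$ with complex numbers and work on the cylinder $\cyl=\C/\pi\Z$, with variable $\xi=\xi_1+i\xi_2$. Let
\[
G(\xi)=\log|2\sin\xi|,\qquad\text{so that}\qquad \Delta G=2\pi\delta_0,\qquad \nabla^\perp G=i\,\overline{\cot\xi}.
\]
The function $G-|\xi_2|$ has zero mean on horizontal circles and decays exponentially, together with its gradient. For a compactly supported measure $\mu$ we set $u[\mu]=\nabla^\perp G*\mu$, so that $\curl u[\mu]=2\pi\mu$. The flat vortex sheet is
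\[
\mu_0=\frac6\pi\dd\xi_1\ \text{ on }\{\xi_2=0\},\qquad u_0=u[\mu_0]=(-6\sgn\xi_2,0).
\]
The number $6$ is convenient below. Any other strength or period is obtained by scaling.

\begin{definition}\label{defsol}
A divergence free field $u$ with $u-u_0\in L^\infty_{\rm loc}([0,\infty);L^2(\cyl))$ is a weak solution of the Euler equations with initial data $u_0$ if
\[
\int_0^\infty\!\!\int_\cyl\bigl(u\cdot\partial_t\Phi+u\otimes u:\nabla\Phi\bigr)+\int_\cyl u_0\cdot\Phi(0,\cdot)=0
\]
for all divergence free $\Phi\in C_c^\infty([0,\infty)\times\cyl)$. It belongs to Delort's class if $\curl u(t)$ is a nonnegative measure with mass bounded in $t$.
\end{definition}

We measure the kinetic energy relative to the free streams, by
\[
\En(u)=\int_\cyl\bigl(|u|^2-36\bigr).
\]
Thus $\En(u_0)=0$.

The two ends of $\cyl$ play the role of the boundary components in \cite{ILNS}. The circulations of $u[\mu]$ at the ends depend only on the mass of $\mu$, and will be constant in time. The smooth, compactly supported, divergence free fields are the fields $\nabla^\perp\varphi$ with $\varphi\in\mathscr Y$, where $\mathscr Y$ is the space of smooth functions which are constant near each end. For $\varphi\in\mathscr Y$ let
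\[
H_\varphi(\xi,\xi')=\tfrac12\bigl(\nabla\varphi(\xi)-\nabla\varphi(\xi')\bigr)\cdot\nabla^\perp G(\xi-\xi'),\qquad H_\varphi(\xi,\xi)=0.
\]
This function is bounded, and it is continuous off the diagonal.

Let $\mathscr M$ be the set of nonnegative, compactly supported measures of mass $6$ which are invariant under $\xi\mapsto-\xi$ and satisfy $\mu(B(\xi,r))\leq Cr^\alpha$ for some $C,\alpha>0$ and all $\xi,r$. Note that $\mu_0\in\mathscr M$. The last two identities below are the analogues of \cite[Lemma 4.2 and Proposition 6.2]{ILNS}.

\begin{lemma}\label{identities}
Let $\mu,\mu'\in\mathscr M$, $u=u[\mu]$, $u'=u[\mu']$ and $\varphi\in\mathscr Y$. Then
\begin{align}
\En(u)&=-2\pi\iint G(\xi-\xi')\dd\mu\dd\mu,\label{energy}\\
\|u-u'\|_{L^2}^2&=-2\pi\iint G(\xi-\xi')\dd(\mu-\mu')\dd(\mu-\mu'),\label{distance}\\
\int_\cyl(u-u')\cdot\nabla^\perp\varphi&=-2\pi\int\varphi\dd(\mu-\mu'),\label{linear}\\
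\int_\cyl u\otimes u:\nabla\nabla^\perp\varphi&=-2\pi\iint H_\varphi\dd\mu\dd\mu.\label{quadratic}
\end{align}
\end{lemma}

\begin{proof}
Since $\int\xi_2\dd\mu=0$, the function $G*\mu-6|\xi_2|$ and its gradient decay exponentially. For smooth measures the first three identities then follow from Green's formula. The left side of \eqref{quadratic} equals $-2\pi\int u\cdot\nabla\varphi\dd\mu$, and it remains to use that $\nabla^\perp G$ is odd.

In general we mollify. The bound on $\mu(B(\xi,r))$ makes $G*\mu$ continuous, so the double integrals of $G$ converge. By \eqref{distance} the mollified velocities, minus $u_0$, form a Cauchy sequence in $L^2$. The right side of \eqref{quadratic} converges because $\mu\otimes\mu$ gives no mass to the diagonal.
\end{proof}

\begin{corollary}\label{equivalence}
Let $\mu(t)\in\mathscr M$ for $t\geq0$ and $u(t)=u[\mu(t)]$. Assume that $u-u_0\in C([0,\infty);L^2)$ and that
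\begin{equation}\label{weakvort}
\int\varphi\dd\mu(t)-\int\varphi\dd\mu_0=\int_0^t\!\!\iint H_\varphi\dd\mu(s)\dd\mu(s)\dd s
\end{equation}
for all $t\geq0$ and $\varphi\in\mathscr Y$. Then $u$ is a weak solution in Delort's class with initial data $u_0$.
\end{corollary}

\begin{proof}
By \eqref{linear} and \eqref{quadratic}, relation \eqref{weakvort} is the momentum equation tested against $\nabla^\perp\varphi$ and integrated in time.
\end{proof}

\section{Three equal point vortices}

For $\lambda>0$ let $K_\lambda(z)=\lambda\cot\lambda z$, and let $K_0(z)=1/z$. The value $\lambda=1$ corresponds to $\cyl$, the value $\lambda=0$ to the plane, and the other values appear when we change the unit of length. A \emph{configuration} is a triple $x=(z_{-1},z_0,z_1)\in\C^3$, considered up to translation. To a real, translation invariant function $F(x)$ we associate the vector field $X_F$ given by $\dot{\bar z}_j=-2i\,\partial F/\partial z_j$. We have $dF(X_{F'})=-dF'(X_F)$.

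With $K=K_\lambda$, three vortices of unit mass move by $\dot{\bar z}_j=-i\sum_{k\neq j}K(z_j-z_k)$. We call this the \emph{free} motion. It is the flow of $X_\Ham$, where
\[
\Ham=\sum_{j<k}\log\bigl|\lambda^{-1}\sin\lambda(z_j-z_k)\bigr|.
\]
We also define
\[
s_j=\sum_{k\neq j}K'(z_j-z_k)-\frac{\lambda^2}3,\qquad Y_j=X_{|s_j|}\quad\text{where }s_j\neq0.
\]
The number $s_j$ is the strain felt by the $j$-th vortex, the last term being due to its own periodic images. The $Y_j$ will be the directions in which we can steer.

\subsection*{The plane}
Let $\lambda=0$, normalize $\sum z_j=0$, and set
\[
I=\frac13\sum|z_j|^2,\qquad Q=\frac13\sum z_j^2,\qquad E=\frac{e^{2\Ham}}{27I^3},\qquad b_j=dE(Y_j).
\]
The \emph{shape} of $x$ is its class modulo rotations and dilations. The function $E$ depends only on the shape and is conserved by the free motion. It equals $1/2$ at the \emph{equispaced} shape $(-z,0,z)$. The fields $X_\Ham$ and $Y_j$ preserve $\sum z_j$ and $I$, since $\Ham$ and $|s_j|$ are invariant under translations and rotations.

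\begin{proposition}\label{resonance}
On $\{0<E\leq1/2\}$ the $s_j$ do not vanish. On $\{0<E<1/2\}$ the function $E$ has no critical point, and the equispaced shape lies in the closure of this set. Moreover, there exist $E_*\in(0,1/2)$, an odd integer $\nu\geq1$, constants $a,P_*>0$ and $c_1\neq0$, and a smooth function $\phi(x)\in\R/2\pi\Z$, defined for $E$ near $E_*$, such that:
\begin{enumerate}
\item[(a)] $d\phi(X_\Ham)=I^{-1}\bigl(c_1(E-E_*)^\nu+O(|E-E_*|^{\nu+1})\bigr)$;
\item[(b)] every free orbit with $I=1$ and $E=E_*$ is $P_*$-periodic, and the mean of $Q$ over it is $4ae^{i\phi}$;
\item[(c)] the mean of $\sum_jb_j^2$ has the same value $\bar b>0$ on all these orbits.
\end{enumerate}
\end{proposition}

This proposition and the next one are proved in the Appendix. For every $\lambda$ we define the \emph{size} of a configuration by
\[
R=\kappa e^{\Ham/3},\qquad \kappa=(27E_*)^{-1/6}.
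\]
It is conserved by the free motion, and in the plane $R^2=I\,(E/E_*)^{1/3}$.

\subsection*{The cylinder}
Let $\lambda=1$ and use the coordinates
\[
z=\tfrac12(z_1-z_{-1}),\qquad w=z_0-\tfrac12(z_1+z_{-1}).
\]
On the invariant set $\{w=0\}$ we have $e^\Ham=2|\sin^3z\cos z|$. The evenly spaced row is the equilibrium $(z,w)=(\pi/3,0)$, and its size is $R_0=\kappa\sqrt3/2$. Let
\[
\mathcal R=\bigl\{w=0,\ |\re z|\leq\pi/3,\ |\sin z|^2\leq3/4,\ 0<R\leq R_0\bigr\}.
\]
Along a free orbit $x(t)$, in the plane or on the cylinder, consider the linear system
\begin{equation}\label{linearized}
\frac{d\hat x}{dt}=DX_\Ham(x(t))\,\hat x+\sum_jq_j(t)Y_j(x(t)),\qquad\hat x(0)=0,
\end{equation}
with continuous real controls $q_j$, on an interval $[0,T]$ with arbitrary $T>0$.

\begin{proposition}\label{kalman}
{\rm (a)} In the plane, if $0<E\leq1/2$, the variation of shape defined by $\hat x(T)$ can be given any value by a choice of the controls. At the equispaced shape this can be done with $q_0=0$.

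{\rm (b)} On the cylinder, the set $\mathcal R$ is invariant under the free motion and the $s_j$ do not vanish on it. The set $\mathcal R\cap\{R<R_0\}$ is open in $\{w=0\}$, contains the segment $0<z<\pi/3$, and contains no critical point of $R|_{w=0}$. Along any orbit in $\mathcal R$, the vector $\hat x(T)=(\hat z,\hat w)(T)$ can be given any value, and $q_0$ has no effect on $\hat w$.
\end{proposition}

\begin{definition}\label{defregular}
A configuration is regular at scale $\rho$, for the kernel $K_\lambda$, if $\lambda\rho\leq M$, if each difference $z_j-z_k$, $j\neq k$, has modulus at most $M\rho$ and lies at distance at least $\rho/M$ from the poles of $K_\lambda$, and if $1/M\leq\rho^2|s_j|\leq M$ for all $j$.
\end{definition}

We fix $M\geq3R_0^2$ so large that these conditions hold, with $M/2$ in place of $M$, in the following cases:
\begin{itemize}
\item $\lambda=0$, $E_*/2\leq E\leq1/2$, and either $\rho=R$ or $1/2\leq I/\rho^2\leq2$;
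\item $\lambda=1$, $x\in\mathcal R$ and $\rho=R$.
\end{itemize}
This is possible by compactness, since the configurations of $\mathcal R$, divided by $R$, approach planar equispaced ones as $R\to0$. Let $b_*$ be the maximum of the $|b_j|$ over the planar configurations which are regular at scale $1$, and set
\[
c_2=\frac{a\bar b}{2b_*},\qquad\beta_*=72aE_*M.
\]

The last ingredient concerns the controlled pendulum
\begin{equation}\label{pendulum}
\vartheta'=c_1p^\nu,\qquad p'=-\beta\sin\vartheta+c_2U(\tau),\qquad(\vartheta,p)\in(\R/2\pi\Z)\times\R.
\end{equation}

\begin{lemma}\label{list}
There is a finite list of pairs $(T,U)$, with $T\geq1$ and $U:[0,T]\to[-1,1]$ piecewise constant, with the following property. For every $\beta\in[0,\beta_*]$, every initial state with $|p|\leq1$, and all $\sigma_1,\sigma_2\in\{\pm1\}$, one of the pairs gives
\begin{equation}\label{goals}
|p(T)|<\frac12,\qquad\sigma_1\int_0^T\cos\vartheta\dd\tau>\frac T2,\qquad\sigma_2\int_0^T\sin\vartheta\dd\tau>1.
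\end{equation}
\end{lemma}

\begin{proof}
We use the following classical theorem, see \cite{Bonnard} and \cite[Chapter 8]{AS}. Let $V_0,V_1$ be analytic vector fields on a connected manifold whose Lie algebra has full rank at every point. If $V_0$ is complete and its recurrent points are dense, then any two points are joined by a trajectory of $V_0+UV_1$, with $U$ piecewise constant and $|U|\leq1$.

In \eqref{pendulum} the drift preserves area and the proper function $c_1p^{\nu+1}/(\nu+1)-\beta\cos\vartheta$, so Poincar\'e's recurrence theorem applies. Bracketing the drift $\nu$ times with $\partial_p$ gives a nonzero multiple of $\partial_\vartheta$. The system is therefore controllable.

Choose $\vartheta_*$ with $\sigma_1\cos\vartheta_*>3/4$ and $0<\sigma_2\sin\vartheta_*\leq c_2/\beta_*$. Steer to $(\vartheta_*,0)$ and stay there, with $U=c_2^{-1}\beta\sin\vartheta_*$, until \eqref{goals} holds. The inequalities are strict, so the same pair works for nearby initial states and nearby $\beta$. We conclude by compactness.
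\end{proof}

\section{Nested clusters of point vortices}

The goal of this section is to show that a cluster can produce a prescribed quadrupole whenever its three parts can. We introduce a small parameter $\delta>0$ and set
\[
\eta=\delta^2,\qquad\ep=\delta^{\nu+1},\qquad\text{so that}\quad\ep^2=\eta^{\nu+1}\quad\text{and}\quad\ep\leq\delta^2.
\]
In Sections 4 and 5, the constants $c$, $C$ and those implicit in $O(\cdot)$ depend neither on $\delta$, nor on the number of vortices, nor on the parameter $h$ introduced later. We take $\delta$ small in terms of these constants.

Consider finitely many \emph{atoms} on $\cyl$, all of the same mass $m'$, which move by
\begin{equation}\label{system}
\dot\xi=i\sum_{\xi'\neq\xi}m'\,\overline{\cot(\xi-\xi')}+v_\xi.
\end{equation}
The $v_\xi$ are the steering velocities. A \emph{cluster} of depth $0$ is an atom, lifted to $\C$. A cluster of depth $n+1$ is the union of three disjoint clusters of depth $n$, its \emph{children}. For a cluster $A$ we denote by $m_A$ its mass and by $\langle\cdot\rangle_A$ the average over its atoms, and we set
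\[
z_A=\langle\xi\rangle_A,\qquad I_A=\langle|\xi-z_A|^2\rangle_A,\qquad Q_A=\langle(\xi-z_A)^2\rangle_A.
\]
The total field and the field external to $A$ are
\[
\mathcal F(\xi)=\sum_{\xi'}m'\cot(\xi-\xi'),\qquad f_A(\xi)=\mathcal F(\xi)-\sum_{\xi'\in A}\frac{m'}{\xi-\xi'}.
\]
On each cluster of depth one the steering will be a combination of the planar fields $Y_j$. It therefore does not contribute to the derivative of $z_A$ or $I_A$, for any cluster of positive depth. By symmetrization, neither do the planar interactions within $A$. Hence
\begin{equation}\label{moments}
\dot{\bar z}_A=-i\langle f_A\rangle_A,\qquad\dot I_A=2\im\bigl\langle(\xi-z_A)f_A(\xi)\bigr\rangle_A.
\end{equation}
We will often change the units of length and mass. The unit of time is then length$^2$/mass, and all the definitions below are invariant under such changes.

A cluster of positive depth will be declared \emph{active} from some time $t_A$ on. From then on it receives \emph{orders} $(S,\rho,q)$, which are functions of time: a nominal strain $S\in\C\setminus\{0\}$, a continuous and piecewise $C^1$ target radius $\rho>0$, and a piecewise continuous demand $q\in[-1,1]$. Its \emph{error} is $e=e_1+ie_2$, where
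\[
e_1(t)=\int_{t_A}^t\Bigl(\frac{\re(SQ_A)}{\rho^2}-aq|S|\Bigr)\dd t',\qquad e_2=\frac12\Bigl(\frac{I_A}{\rho^2}-1\Bigr).
\]

\begin{definition}
The cluster is compliant if $|e_1|,|e_2|\leq\delta$. Its orders are admissible if:
\begin{enumerate}
\item[(A1)] $f_A$ is holomorphic on $B(z_A,2\rho)$, and $|f_A'-S|\leq\delta|S|$ there;
\item[(A2)] $|S|\rho^2\leq M\ep^2m_A$ and $|\dot\rho|\leq\delta|S|\rho$;
\item[(A3)] $S$ is piecewise $C^1$ with $|\dot S|\leq\delta^{-1}|S|^2$, and it is continuous except for at most one jump, of relative size at most $\delta$.
\end{enumerate}
\end{definition}

If $A\subset B(z_A,2\rho)$ and the orders are admissible, then \eqref{moments} gives $\dot I_A=2\im(SQ_A)+O(\delta|S|\rho^2)$, and therefore
\begin{equation}\label{interface}
\frac{SQ_A}{\rho^2}=aq|S|+\dot e+O(\delta|S|).
\end{equation}
So, for a compliant cluster, $Q_A$ is close to $a\rho^2q|S|/S$ after integration in time. This is the direction of the quadrupole for which the strain exerts no torque on the cluster.

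Next, let $A_{-1},A_0,A_1$ be clusters of the same mass $m$, with union $A$. Denote their centers by $z_j$, their quadrupoles by $Q_j$, and let $x=(z_j)$. We say that they are \emph{directed} with kernel $K=K_\lambda$, scale $\rho(t)$ and demands $q_j(t)\in[-1,1]$ in either of two cases:
\begin{itemize}
\item they are active, and $A_j$ receives the orders $(ms_j(x),\ep\rho,q_j)$;
\item they are atoms, $\lambda=0$, and their steering velocities are the components of
\begin{equation}\label{steering}
\frac a2\,m\,\ep^2\rho^2\sum_jq_jY_j(x).
\end{equation}
\end{itemize}
In both cases we write $g(\xi)=\mathcal F(\xi)-\sum_{\xi'\in A}m'K(\xi-\xi')$ for the remaining field.

\begin{lemma}\label{reduction}
Consider three directed clusters, in units where $m=1$, on a time interval where $1/2\leq\rho\leq2$. Assume that $x$ is regular at scale $\rho$, that $A_j\subset B(z_j,2\ep\rho)$, and that $g$ is holomorphic with $g'=O(\ep^2)$ on a convex set containing these three discs.
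\begin{enumerate}
\item[(a)] Modulo translations, $\dot x=X_\Ham(x)+O(\ep^2)$.
\item[(b)] If also $\dot\rho=O(\ep^2)$, the orders of the $A_j$ are admissible.
\item[(c)] If in addition the $A_j$ are compliant, or are atoms, then
\begin{equation}\label{effective}
\dot x=X_\Ham(x)+\frac a2\ep^2\rho^2\sum_jq_jY_j(x)+\bigl(i\,\overline{g(z_j)}\bigr)_j+\dot{\mathsf r}+O(\delta\ep^2),
\end{equation}
for some Lipschitz function $\mathsf r(t)=O(\delta\ep^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For atoms everything follows from \eqref{steering}. Otherwise, the interactions within $A_j$ do not move its center, because $K$ is odd. Expanding the other interactions about the centers, we get
\begin{equation}\label{multipole}
\dot{\bar z}_j=-i\sum_{k\neq j}\Bigl(K(z_j-z_k)+\frac{Q_j+Q_k}2K''(z_j-z_k)\Bigr)-ig(z_j)+O(\ep^3).
\end{equation}
Since $Q_j=O(\ep^2)$, this proves (a).

On $B(z_j,2\ep\rho)$ we have
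\[
f_{A_j}(\xi)=\bigl\langle(K-K_0)(\xi-\cdot)\bigr\rangle_{A_j}+\sum_{k\neq j}\bigl\langle K(\xi-\cdot)\bigr\rangle_{A_k}+g(\xi),
\]
so $f_{A_j}'=s_j+O(\ep)$. As $|s_j|\geq1/(4M)$ and $\ep\leq\delta^2$, condition (A1) holds. Condition (A2) follows from $\rho^2|s_j|\leq M$ and $\dot\rho=O(\ep^2)$. By (a) we have $\dot s_j=O(1)$, which gives (A3).

To prove (c), we write \eqref{interface} as
\begin{equation}\label{replace}
Q_j=a\ep^2\rho^2q_j\frac{\bar s_j}{|s_j|}+\frac{\ep^2\rho^2}{s_j}\,\dot e_{A_j}+O(\delta\ep^2)
\end{equation}
and insert it in \eqref{multipole}. The quadrupole terms in \eqref{multipole} form the field of the function $\frac12\re\sum_jQ_js_j(x)$, with the $Q_j$ frozen. Since $d|s_j|=\re(\bar s_j\,ds_j)/|s_j|$, the first term of \eqref{replace} produces the fields $Y_j$ in \eqref{effective}. The second produces terms $\ep^2\Gamma\dot e_{A_j}$ with $\Gamma,\dot\Gamma=O(1)$. Each of them equals $\frac d{dt}(\ep^2\Gamma e_{A_j})+O(\delta\ep^2)$, because $e_{A_j}=O(\delta)$.
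\end{proof}

We now specify how an active cluster $A$, with orders $(S,\rho,q)$, treats its children. It directs them with the planar kernel and with the scale $\rho$. We call $A$ \emph{regular} if the configuration $x$ of its children is regular at scale $\rho$ and $|z_j-z_A|\leq\frac32\rho$ for all $j$. If $A$ and all its descendants of positive depth are regular, then by induction
\begin{equation}\label{containment}
A_j\subset B(z_j,2\ep\rho)\subset B(z_A,2\rho).
\end{equation}

The demands $q_j$ are chosen on consecutive time intervals, called \emph{windows}, the first of which starts at $t_A$. At the start $t_0$ of a window we require
\begin{equation}\label{start}
|E(x)-E_*|\leq\eta,\qquad|e_1|\leq\delta/2,\qquad|e_2|\leq\delta/2.
\end{equation}
Take units in which the children have mass $1$ and $\rho(t_0)=1$. Let $S_0=S(t_0)$ and
\[
p=\frac{E(x)-E_*}\eta,\qquad\vartheta=\phi(x)+\arg S_0,\qquad\beta=\frac{24aE_*|S_0|}{\ep^2}.
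\]
By (A2) we have $|S_0|\leq3M\ep^2$, so $\beta\leq\beta_*$. Choose signs with $\sigma_1e_1(t_0)\leq0$ and $\sigma_2e_2(t_0)\leq0$. Let $(T,U)$ be the first pair in the list of Lemma \ref{list} which works for these signs, this $\beta$ and the state $(\vartheta,p)(t_0)$. The window then has length $T\eta^{-\nu}$, and on it
\begin{equation}\label{rule}
q_j=U(\tau)\,\frac{b_j(x/\rho)}{b_*},\qquad\tau=\eta^\nu(t-t_0).
\end{equation}

\begin{proposition}\label{relay}
Let $A$ be activated at a time $t_A$ at which \eqref{start} holds. Assume that, on $[t_A,t_1]$, the cluster $A$ and its descendants of positive depth are regular, the orders of $A$ are admissible, and its children are compliant or are atoms. Then \eqref{start} holds at the start of every window in $[t_A,t_1]$, and on the whole interval $A$ is compliant and satisfies $E(x)=E_*+O(\eta)$. In particular, the inequalities defining the regularity of $A$ are strict.
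\end{proposition}

\begin{proof}
Consider a window at whose start \eqref{start} holds, in the units above, and restrict it to $t\leq t_1$. The list in Lemma \ref{list} is finite, so $|S_0|T\eta^{-\nu}=O(\eta)$. From (A3) and (A2) we get, throughout the window,
\[
S=S_0(1+O(\delta)),\qquad\rho=1+O(\delta\eta).
\]
By \eqref{interface} we have $\dot e=O(|S_0|)$, hence
\begin{equation}\label{smallchange}
e(t)-e(t_0)=O(\delta^2).
\end{equation}
Thus $A$ is compliant during the window. Also $I(x)=I_A+O(\ep^2)=1+O(\delta)$ and $Q(x)=Q_A+O(\ep^2)$. It remains to control $E$ and to recover \eqref{start} at the end of the window.

By \eqref{containment}, Lemma \ref{reduction} applies with $g=f_A$. By (A1), the term containing $g$ in \eqref{effective} equals $X_F+O(\delta\ep^2)$ modulo translations, where $F=\frac32\re(S_0Q)$. Since $dI(X_F)=2\im(S_0Q)$, we have
\begin{equation}\label{torque}
dE(X_F)=-2E\,dF(X_\Ham)-\frac{6E}I\im(S_0Q).
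\end{equation}

Let $p_*$ bound $|p|$ along all the solutions of \eqref{pendulum} considered in Lemma \ref{list}. We argue for as long as the true $p$ satisfies $|p|\leq p_*+1$. Cut the window into intervals of length $P_*$. On each of them, by Lemma \ref{reduction}(a), $x$ stays within $O(\delta)$ of a free orbit with $I=1$ and $E=E_*$. Apply $dE$ to \eqref{effective} and integrate over such an interval, on which $U$ is constant. The field $X_\Ham$ does not contribute. The term $\dot{\mathsf r}$ contributes $O(\delta\ep^2)$ after an integration by parts. The first term on the right of \eqref{torque} has zero mean on a periodic orbit. Using \eqref{rule} and Proposition \ref{resonance}(b),(c), we find that $E$ changes by
\[
\ep^2\int\bigl(c_2U-\beta\sin\vartheta\bigr)\dd t+O(\delta\ep^2).
\]
A bounded number of intervals contain a jump of $U$ or are incomplete, and on each of these $E$ changes by $O(\ep^2)$. Since $\ep^2=\eta^{\nu+1}$, we obtain in the variable $\tau$
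\[
p(\tau)=p(0)+\int_0^\tau\bigl(c_2U-\beta\sin\vartheta\bigr)\dd\tau'+O(\delta).
\]
Proposition \ref{resonance}(a) and Lemma \ref{reduction}(a) give
\[
\frac{d\vartheta}{d\tau}=c_1p^\nu+O(\delta).
\]
By Gronwall's lemma, $(\vartheta,p)$ stays within $O(\delta)$ of the solution of \eqref{pendulum} with the same initial state. In particular $|p|$ never reaches $p_*+1$, and $|p|\leq1$ at the end of the window.

Finally, we integrate \eqref{interface} over a complete window and average $Q$ in the same way. The increment of $e$ is
\[
|S_0|\eta^{-\nu}\Bigl(4a\int_0^Te^{i\vartheta}\dd\tau-a\int_0^Tq\dd\tau+O(\delta)\Bigr).
\]
By \eqref{goals} and $|q|\leq1$, its real part has the sign $\sigma_1$ and its imaginary part has the sign $\sigma_2$. These signs are opposite to those of $e_1(t_0)$ and $e_2(t_0)$. Together with \eqref{smallchange}, this shows that $|e_1|,|e_2|\leq\delta/2$ at the end of the window. So \eqref{start} propagates.

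The last assertion follows from the choice of $M$ and from $|z_j-z_A|^2\leq2I(x)\leq2(1+2\delta)\rho^2$.
\end{proof}

\begin{remark}
The bound $\delta$ assumed for the errors of the children is the bound obtained for the parent. This is why the proposition can be iterated through any number of generations with the same $\delta$.
\end{remark}

\section{Tripling the period}

From now on the system of atoms is symmetric under $\xi\mapsto-\xi$ and has period $\pi\ell$, where $1/\ell$ is a power of $3$. Equation \eqref{system} respects these symmetries. We therefore prescribe the clusters and the steering in one period of the upper half, and copy them to the rest. The field $\mathcal F$ does not depend on which period is used to describe the system.

Let $h$ be a large parameter. The system is \emph{ready at scale} $\ell$ if it has period $\pi\ell$ and one period of its upper half is a single active cluster $A$ with
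\begin{equation}\label{ready}
m_A=3\ell,\qquad\im z_A=3h\ell,\qquad S=-1/\ell,\qquad\rho=3\ep R_0\ell.
\end{equation}
All the descendants of positive depth of an active cluster are active. For $N\geq1$, we start at time $0$ from a system which is ready at scale $3^{-N}$ and in which $A$ consists of three atoms of mass $3^{-N}$, with $E=E_*$ and $I=\rho^2$. This cluster is activated at time $0$.

The passage from scale $\ell/3$ to scale $\ell$ is called \emph{stage} $\ell$. During this stage, one period of the upper half consists of three clusters of mass $\ell$. We denote their union by $A$, their configuration by $x$, and we write $\im z_A=Z\ell$.

\begin{proposition}\label{stage}
For every small $\delta$ there exist $r_0,h_0>0$, and for every $h\geq h_0$ there exists $T_1$, all independent of $N$, with the following properties. The stages $\ell=3^{-N+1},\dots,1$ can be carried out in succession, and stage $\ell$ lasts between $\ell$ and $T_1\ell$. During it all active clusters are regular, the three clusters of mass $\ell$ are directed with a scale $\rho\in[r_0\ell,M\ell]$ at which $x$ is regular, and $h-2\leq Z\leq3h$.

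The last stage can be prolonged for all time. The same conclusions then hold, with $|\dot Z|\leq1$ in place of $Z\leq3h$.
\end{proposition}

\begin{proof}
Dividing lengths, masses and times by $\ell$, we may describe the stage with $\ell=1$. At its start, $x$ is the evenly spaced row $(z,w)=(\pi/3,0)$ and $Z=h$. The stage has five steps. In Steps 1--3 the three clusters are directed with the kernel $\cot$ and the scale $\rho=R(x)$. Their $S$ and $\rho$ are continuous at the start of the stage, because $s_j=-3$ and $R=R_0$ at the row. In Steps 4 and 5 the cluster $A$ is itself active.

The lower half produces the field $g(\xi)=3\langle\cot(\xi+\cdot)\rangle_A$. In a horizontal strip of bounded width around $A$ we have $|g+3i|+|g'|\leq Ce^{-4Z}$. Since $\cot$ is odd,
\begin{equation}\label{drift}
\dot z_A=i\,\overline{\langle g\rangle_A}=-3+O(e^{-4Z}).
\end{equation}
We take $h_0$ so large that these error terms are at most $\ep^3$ when $Z\geq h-2$.

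We use a continuity argument, starting from time $0$. Suppose that up to the present time all active clusters have been regular, that $Z\geq h-2$, and that in Steps 1--3 the configuration $x$ has been regular at scale $R$. In Steps 1--3, Lemma \ref{reduction}(a) gives $\dot R=O(\ep^2)$ in units where $R\simeq1$, so the three clusters receive admissible orders. In Steps 4 and 5 we will check directly that the orders of $A$ are admissible. Applying Lemma \ref{reduction}(b) from the top down, we see that all orders have been admissible. Applying Proposition \ref{relay} from the bottom up, we see that all active clusters have been compliant, and regular with strict inequalities. So it only remains to check, in each step, that the conditions on $x$ and $Z$ hold strictly too. Under these conditions the atoms stay apart, and for fixed $N$ the windows have length bounded below. Thus \eqref{system} is an ordinary differential equation with finitely many switches in bounded time, and its solution continues.

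Steps 1--3 consist of \emph{moves}. A move which starts at the configuration $x$ lasts $R(x)^2$. Let $\Psi(x)$ be the result of the free motion over that time. In units where $R(x)=1$, relation \eqref{effective} and Gronwall's lemma show that the move ends at
\begin{equation}\label{move}
\Psi(x)+\ep^2L_xq+O(\delta\ep^2),
\end{equation}
where $L_xq$ is $a/2$ times the final value of the solution of \eqref{linearized}. The same expansion holds at intermediate times, and the constant in the remainder is uniform for $|q_j|\leq1$.

By a \emph{chain} we mean a finite sequence with $|x_{n+1}-\Psi(x_n)|\leq\delta\ep^2$. Suppose that a chain lies in a compact set, independent of $\delta$, on which $L_x$ is onto. Near this set $L_x$ has uniformly bounded right inverses. If a move starts within $O(\delta\ep^2)$ of $x_n$, we can choose $q=O(\delta)$ such that the first two terms of \eqref{move} add up to $x_{n+1}$. The distance to $x_{n+1}$ at the end of the move is then just the remainder in \eqref{move}. Errors do not accumulate, and the chain is followed to within $O(\delta\ep^2)$, however long it is.

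\medskip
\emph{Step 1: leaving the row.} Let $R_1\in(0,R_0)$ be a small constant, independent of $\delta$, to be fixed in Step 2. There is a chain in $\mathcal R\cap\{R\geq R_1\}$ from the row to the level $R=R_1$. Indeed, we first jump to a real $z$ slightly below $\pi/3$, and then use each jump to decrease $R$, which is conserved by $\Psi$ and has no critical point on the way. By Proposition \ref{kalman}(b) we can follow this chain. The configuration stays close to $\mathcal R$, so it is regular with strict inequalities.

\medskip
\emph{Step 2: contraction.} We now decrease $R$ until it is below a number $R_2=R_2(\delta)$, to be fixed in Step 3. We set
\[
q_0=\sin(2\arg z)
\]
and use $q_{\pm1}$ to keep $w$ small. For small $R$ the rescaled motion is close to the planar equispaced one, near which $w/z$ is a coordinate for the shape. By Proposition \ref{kalman}(a), the $w$-component of $L_x$, restricted to $q_0=0$, has uniformly bounded right inverses. The demand $q_0$ does not affect this component when $w=0$. Arguing as for chains, we maintain
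\[
w=O(\delta\ep^2R)\qquad\text{with}\qquad q_{\pm1}=O(\delta).
\]

The relative decrease of $R$ in one move will be of order $\ep^2R^2$, which may be smaller than the remainder in \eqref{move}. We detect it through the exact identity \eqref{moments}. We use the units of the stage. Let $\Lambda(z)=z\cot z-1=-z^2/3+O(z^4)$. Symmetrizing in \eqref{moments} and expanding about the centers, we get
\begin{align*}
\dot I_A&=3\im\bigl\langle\langle\Lambda(\xi-\xi')\rangle_A\bigr\rangle_A+O(\ep^3R^2)\\
&=\frac13\im\sum_{j,k}\Lambda(z_j-z_k)-\frac23\im\sum_jQ_j+O(\ep^2R^4+\ep^3R^2).
\end{align*}
From \eqref{multipole} and $\cot''z=2z^{-3}+O(z)$ we get
\[
\dot z=dz(X_\Ham)+i\,\overline{z^{-3}\bigl(Q_0+\tfrac58(Q_1+Q_{-1})\bigr)}+O(\ep^2R^3+\ep^3R^{-1}).
\]
Define $J=I_A+F_1(z)$, where
\[
F_1(z)=\tfrac23|\sin^3z\cos z|^{2/3}-\tfrac23|z|^2=-\tfrac49|z|^2\re z^2+O(|z|^6).
\]
The function $F_1$ is real analytic near $0$, and $J$ is comparable to $R^2$.

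The terms of $\dot J$ which come from the free motion add up to the derivative of $I(x)+F_1(z)$ along $X_\Ham$. This derivative vanishes on $\{w=0\}$, where $I(x)=\frac23|z|^2$ and $I(x)+F_1(z)$ is a function of $\Ham$. It is therefore $O(R|w|)=O(\delta\ep^2R^2)$.

The other terms, up to $O(\ep^2R^4+\ep^3R^2)$, are linear in the $Q_j$, with coefficients which are smooth functions of $\arg z$. We integrate them over a move, using \eqref{replace} and an integration by parts. The clusters $A_{\pm1}$ contribute $O(\delta\ep^2R^4)$. Since $s_0=-2z^{-2}(1+O(R^2+\ep^2))$, we may replace $Q_0$ by $\theta z^2$, with the real number $\theta=-a\ep^2R^2q_0/|z|^2$. This value of $Q_0$ contributes $-\frac23\theta\im z^2$ to $\dot I_A$. It contributes the rotation $i\theta z/|z|^2$ to $\dot z$, hence $\frac89\theta\im z^2$ to the derivative of $F_1$. So the increment of $J$ over a move is
\[
-\frac29a\ep^2R^2\int\sin^2(2\arg z)\dd t+O\bigl((\delta+R^2)\ep^2R^4\bigr).
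\]
During a move, $\arg z$ advances at an almost constant rate, close to $3/(2|z|^2)$, so the integral is at least $cR^2$. We fix $R_1$, and then $\delta$, small enough. Then $J$ decreases by at least $c\ep^2J^2$ in each move. Consequently $R$ remains $O(R_1)$, the configuration stays close to $\mathcal R$, and $R\leq R_2$ after a number of moves bounded in terms of $\delta$.

\medskip
\emph{Step 3: reaching the resonance.} In the plane, $\Psi$ acts on shapes. By Proposition \ref{resonance} there is a chain of shapes in $\{E_*\leq E\leq1/2\}$ from the equispaced shape to the level $E=E_*$, constructed as in Step 1. Let $n_0$ be its length and fix $R_2=2^{-n_0}\ep^2$. Since $R$ changes by less than a factor $2$ in a move, we have $R\leq\ep^2$ during the next $n_0$ moves. In the units of a move the kernel is $K_R=K_0+O(\ep^4)$, so \eqref{move} holds with the planar $\Psi$ and $L_x$. By Proposition \ref{kalman}(a), the shape can follow the chain, and $x$ is regular with strict inequalities.

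At the end, $E=E_*+O(\delta\ep^2)$ and $I_A=R^2(1+O(\ep^2))$. We now activate $A$, with $S=-1$ and with $\rho$ equal to the current value of $R$. Condition \eqref{start} holds. The target radii of the children are continuous. Their nominal strains pass from the kernel $\cot$ to the planar one, a jump of relative size $O(\ep^4)$. This is the only jump they will ever undergo.

\medskip
\emph{Step 4: restoring the size.} We give $A$ the orders $S=-1$, $q=0$ and $\dot\rho=\delta\rho$, until $\rho=3\ep R_0$. On $B(z_A,2\rho)$ we have
\[
f_A=3\bigl\langle(K_1-K_0)(\xi-\cdot)\bigr\rangle_A+g,\qquad\text{so}\qquad f_A'=-1+O(\ep^2).
\]
Since $M\geq3R_0^2$, the orders are admissible, and the same will be true in Step 5.

The duration of Steps 1--4 is bounded by a number $T_0$, and the scale is bounded below by a number $r_0>0$, both depending only on $\delta$. In view of \eqref{drift}, we can enlarge $h_0$ so that $|Z-h|\leq1$ during these steps.

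\medskip
\emph{Step 5: moving away from the axis.} We give $A$ the orders
\[
S=-1,\qquad\rho=3\ep R_0,\qquad q=\sin(4\re z_A).
\]
Expanding \eqref{drift} about the center, we get
\[
\dot{\bar z}_A=-3i\bigl(\cot2z_A+Q_A\cot''(2z_A)\bigr)+O(\ep^3e^{-4Z}).
\]
The first term preserves $G(2z_A)=2Z+O(e^{-4Z})$. We also have $\cot2z_A=-i+O(e^{-4Z})$ and $\cot''(2z_A)=8ie^{4iz_A}+O(e^{-8Z})$. Therefore
\[
\frac d{dt}G(2z_A)=2\re\bigl(\overline{\cot2z_A}\;\dot{\bar z}_A\bigr)=-48\im\bigl(Q_Ae^{4iz_A}\bigr)+O(\ep^3e^{-4Z}).
\]
By \eqref{interface}, $Q_A=-\rho^2(aq+\dot e+O(\delta))$. After an integration by parts, the increment of $G(2z_A)$ over a unit of time is
\[
48a\rho^2e^{-4Z}\Bigl(\int\sin^2(4\re z_A)\dd t+O(\delta)\Bigr)\geq c\ep^2e^{-4Z},
\]
where we used \eqref{drift}. Hence $Z$ stays above $h-2$, and it reaches $3h$ in a time bounded in terms of $\delta$ and $h$. At that moment \eqref{ready} holds and the stage ends. It has lasted at least $2h\geq1$, because $|\dot Z|\leq1$. To prolong the last stage, we simply never leave Step 5.
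\end{proof}

\section{Non-uniqueness in Delort's class}

We can now state and prove the main result.

\begin{theorem}\label{main}
For every $\alpha_0>0$ there exist $\alpha\in(0,\alpha_0)$, constants $c,C>0$, and a global weak solution $u$ of the Euler equations on $\cyl$, in Delort's class, whose initial data is the flat vortex sheet $u_0$, such that $u-u_0\in C([0,\infty);L^2(\cyl))$ and, for every $t>0$:
\begin{enumerate}
\item[(a)] $\curl u(t)$ is a nonnegative measure with the same mass as $\curl u_0$;
\item[(b)] its support has Hausdorff dimension $\alpha$ and lies in $\{c\min(t,1)\leq|\xi_2|\leq Ct\}$;
\item[(c)] $\En(u(t))\leq\En(u_0)-c\min(t,1)$ and $\|u(t)-u_0\|_{L^2}^2\leq Ct$.
\end{enumerate}
In particular, $u(t)\neq u_0$ for every $t>0$.
\end{theorem}

\begin{proof}
Fix $\delta$ so small that Proposition \ref{stage} applies and that
\[
\alpha=\frac{\log3}{\log(1/\ep)}<\min(\alpha_0,1).
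\]
The parameter $h\geq h_0$ is chosen below. In this proof, constants may depend on $\delta$. The numbered constants $C_1,C_2,C_3$ do not depend on $h$, and no constant depends on $N$.

Let $\mu^N(t)$ be the sum of the atoms of the system of Proposition \ref{stage}, with the last stage prolonged. It is a nonnegative symmetric measure of mass $6$. Let $\ell=\ell^N(t)$ be the stage in progress at time $t$. The bounds on the durations give
\begin{equation}\label{scales}
c\min(t,1)\leq\ell\leq3t+3^{-N+1}.
\end{equation}
By regularity, $\mu^N(t)$ is supported in the two strips
\begin{equation}\label{strips}
\bigl||\xi_2|-Z\ell\bigr|\leq C_1\ell,\qquad\text{where}\quad(h-2)\ell\leq Z\ell\leq3h\ell+t.
\end{equation}
In particular $\mu^N(0)\rightharpoonup\mu_0$, since the period of $\mu^N(0)$ tends to zero.

Let $j\geq0$ satisfy $3^{-j}\ell\geq3^{-N}$. There are $2\cdot3^{j+1}/\ell$ clusters of mass $3^{-j}\ell$. By \eqref{containment}, each lies in a disc of radius $C\ep^j\ell$. By regularity and induction on $j$, two different ones are at distance at least $r_0\ep^j\ell/(2M)$. A disc of smaller diameter meets at most one of them, and therefore
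\begin{equation}\label{frostman}
\mu^N(t)\bigl(B(\xi,r)\bigr)\leq C_2\,\ell\,(r/\ell)^\alpha+3^{-N}\qquad\text{for }0<r\leq\ell.
\end{equation}

\medskip
We next pass to the limit in the weak vorticity formulation. For $\varphi\in\mathscr Y$, equation \eqref{system} gives
\[
\frac d{dt}\int\varphi\dd\mu^N=\iint H_\varphi\dd\mu^N\dd\mu^N+\sum_\xi m'\,v_\xi\cdot\nabla\varphi(\xi),\qquad m'=3^{-N}.
\]
In a cluster of depth one with target radius $\rho$, the velocities \eqref{steering} sum to zero and are $O(m'/\rho)$. We may thus subtract from $\nabla\varphi$ its value at the center, and the cluster contributes at most $C(m')^2\|\nabla^2\varphi\|_{L^\infty}$ to the last sum. There are $2/m'$ such clusters, so
\begin{equation}\label{approxweak}
\frac d{dt}\int\varphi\dd\mu^N=\iint H_\varphi\dd\mu^N\dd\mu^N+O\bigl(3^{-N}\|\nabla^2\varphi\|_{L^\infty}\bigr).
\end{equation}
The right side is bounded independently of $N$. By \eqref{strips} and the Arzel\`a--Ascoli theorem, a subsequence of $\mu^N(t)$ converges weakly, for every $t$, to a weakly continuous family $\mu(t)$ of nonnegative symmetric measures of mass $6$, with $\mu(0)=\mu_0$.

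Fix $t>0$. By \eqref{scales}, along a further subsequence $\ell^N(t)$ is equal to a constant $\ell$ and $Z$ converges. Then $\mu(t)$ has period $\pi\ell$ and satisfies \eqref{scales}--\eqref{frostman} without the terms involving $N$. Hence $\mu(t)\in\mathscr M$. In particular $\mu(t)\otimes\mu(t)$ gives no mass to the diagonal, so the double integral in \eqref{approxweak} converges for each $t$. By dominated convergence, $\mu$ satisfies \eqref{weakvort}.

Let $u(t)=u[\mu(t)]$. Part (a) is clear. If $h\geq C_1+3$, the inclusion in (b) follows from \eqref{scales} and \eqref{strips}. For each $j$, the covering by $2\cdot3^{j+1}/\ell$ closed discs of radius $C\ep^j\ell$ passes to the limit, so $\supp\mu(t)$ has dimension at most $\alpha$. By \eqref{frostman}, its dimension is at least $\alpha$.

\medskip
We turn to the energy. Let $\tilde\mu\in\mathscr M$ be obtained from one period of $\mu(t)$ by dividing lengths and masses by $\ell$. Then $u(t,\xi)=u[\tilde\mu](\xi/\ell)$, and by \eqref{energy}
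\[
\En(u(t))=\ell\,\En(u[\tilde\mu])=-2\pi\ell\iint G(\xi-\xi')\dd\tilde\mu\dd\tilde\mu.
\]
We have $\tilde\mu(B(\xi,r))\leq C_2r^\alpha$ for $r\leq1$. The negative part of $G$ is bounded apart from a logarithmic singularity, so the pairs of points lying in the same strip contribute at least $-C_3$ to the double integral. The pairs in opposite strips have total mass $18$, and $G(\xi)\geq|\xi_2|-1$ when $|\xi_2|\geq1$. Therefore
\[
\iint G(\xi-\xi')\dd\tilde\mu\dd\tilde\mu\geq18\bigl(2(h-2-C_1)-1\bigr)-C_3.
\]
We fix $h$ so that the right side is at least $1$. Then $\En(u(t))\leq-2\pi\ell\leq-c\min(t,1)$. Since $G*\mu_0=6|\xi_2|$, identity \eqref{distance} gives
\[
\|u(t)-u_0\|_{L^2}^2=\En(u(t))+24\pi\int|\xi_2|\dd\mu(t)\leq Ct.
\]
This proves (c), and the continuity of $u$ at $t=0$.

For $t$ in a compact subset of $(0,\infty)$ we have $\mu(t)(B(\xi,r))\leq Cr^\alpha$ with a uniform constant. The singularity of $G$ is then uniformly integrable, and the weak continuity of $\mu$ implies, by \eqref{distance}, that $u-u_0$ is continuous with values in $L^2$. Corollary \ref{equivalence} now shows that $u$ is a weak solution in Delort's class.
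\end{proof}

\begin{corollary}
The flat vortex sheet is the initial data of uncountably many weak solutions in Delort's class which satisfy $\En(u(t))\leq\En(u_0)$ for all $t$.
\end{corollary}

\begin{proof}
For each $t_0\geq0$, take $u_0$ up to time $t_0$ and $u(t-t_0)$ afterwards.
\end{proof}

\section{Final remarks and conclusion}

We have shown that the simplest vortex sheet does not determine its own evolution, even when the vorticity is required to remain a nonnegative measure. The solutions lift to periodic weak solutions in the plane. They satisfy the weak vorticity formulation, they conserve the circulations at both ends, and their energy never exceeds its initial value. This form of the energy inequality is the one which gives weak-strong uniqueness for Lipschitz flows \cite{BDS}. For an analytic sheet it does not, even together with the sign condition.

There are two things which we have not proved. First, the energy is below its initial value at all positive times, but we do not claim that it is monotone. It would be interesting to know whether the flat sheet has a non-stationary solution in Delort's class with constant energy. Second, our approximations are point vortex systems with a steering which disappears in the sense of \eqref{approxweak}. We do not know whether the solution can be reached by mollifying the initial data or by vanishing viscosity. The spontaneous stochasticity observed in \cite{TBM} concerns limits of that kind. Non-uniqueness in Delort's class is necessary for it, as long as the approximations have nonnegative vorticity, but it is not sufficient.

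Finally, the flatness of the sheet was used to reduce each stage to a problem about three bodies. Section 4 does not use periodicity. It is therefore natural to ask whether every smooth vortex sheet of positive strength has more than one evolution in Delort's class.

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Propositions \ref{resonance} and \ref{kalman}. The reduction of the planar three-vortex problem to one degree of freedom is classical, see \cite{Aref}.

\begin{proof}[Proof of Proposition \ref{resonance}]
Write $z_j=\sa e^{2\pi ij/3}+\sbb e^{-2\pi ij/3}$ and $D=\sa^3-\sbb^3$. Then $I=|\sa|^2+|\sbb|^2$, $Q=2\sa\sbb$ and $e^\Ham=3\sqrt3\,|D|$, and the free motion is
\begin{equation}\label{ab}
\dot{\bar\sa}=-i\sa^2/D,\qquad\dot{\bar\sbb}=i\sbb^2/D.
\end{equation}
By scaling we take $I=1$. The shapes form a sphere, with coordinates $y=|\sa|^2-|\sbb|^2$ and $\gamma=\arg(\sa/\sbb)$. The collinear shapes form the equator $y=0$. We have $|Q|=\sqrt{1-y^2}$ and
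\[
E=|D|^2=\tfrac14\bigl(1+3y^2-(1-y^2)^{3/2}\cos3\gamma\bigr).
\]
For a rotation invariant function $F$, the field $X_F$ projects to
\begin{equation}\label{reduced}
\dot\gamma=\tfrac43\partial_yF,\qquad\dot y=-\tfrac43\partial_\gamma F.
\end{equation}

The derivative of $E$ with respect to $y^2$ is positive, and $E=1$ at the poles. So the critical points in $\{E\leq1/2\}$ are three nondegenerate minima on the equator, where $E=0$, and three saddles on the equator, where $E=1/2$. The saddles are the equispaced shape and its relabelings. Each level $0<E<1/2$ consists of three closed orbits, which differ by a relabeling. The one around $(y,\gamma)=(0,0)$ is a curve $y=\pm y(\gamma)$, $|\gamma|\leq\gamma_0<\pi/3$, with $y(\gamma)$ even and decreasing in $|\gamma|$. Also, $s_j=0$ only for right isosceles triangles, for which $E=27/32$. This proves the first assertions.

Let $\chi=\arg Q$ and $\Xi=(|\sa|^6-|\sbb|^6)/E=(3y+y^3)/(4E)$. From \eqref{ab}, the arguments of $\sa$ and $\sbb$ have derivatives $(1+\Xi)/(1+y)$ and $(1-\Xi)/(1-y)$. Hence
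\[
\dot\chi=\frac{2(1-\Xi y)}{1-y^2}.
\]
This is positive. Indeed, $E\geq(|\sa|^3-|\sbb|^3)^2$, so for $0<|y|<1$
\[
\Xi y\leq\frac{|\sa|^3+|\sbb|^3}{|\sa|^3-|\sbb|^3}\cdot\frac{|\sa|^2-|\sbb|^2}{|\sa|^2+|\sbb|^2}<1.
\]

Let $P(E)$ be the time between two consecutive collinear configurations, and $\Theta(E)$ the increment of $\chi$ in that time. Both are analytic on $(0,1/2)$. As $E\to0$, the orbit shrinks to a nondegenerate minimum of $E$ and is traversed by the flow of $\frac12\log E$, so $P=O(E)$ and $\Theta\to0$. As $E\to1/2$, the orbit spends an unbounded time near the saddles, where $\dot\chi=2$, so $\Theta\to\infty$. Thus $\Theta-2\pi$ has a zero $E_*$ of odd order $\nu$.

We define $\phi$ to be $\chi+\pi$ at collinear configurations, and we extend it along the free motion by
\[
\dot\phi=\frac{\Theta(E)-2\pi}{P(E)\,I}.
\]
The two prescriptions agree modulo $2\pi$ from one collinear configuration to the next. The orbits cross the equator transversally, so $\phi$ is smooth. This proves (a).

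Let $E=E_*$. After the time $2P$ both the shape and $Q$ return to their values, so $x$ returns to $\pm x$. The orbit is therefore periodic, with period $P_*=4P$. Start at a collinear configuration and let $\psi=\chi-\chi(0)$. The function $Q$ has period $P$, and $y^2$ is symmetric about $t=P/2$. Hence
\[
\int_0^PQ\dd t=2Q(0)\int_0^\pi W\cos\psi\dd\psi,\qquad W=\frac{|Q|}{\dot\chi}=\frac{(1-y^2)^{3/2}}{2(1-\Xi y)}.
\]
Since $E<1/2$, we have $\Xi y\geq y^2$ and
\[
\frac{d\log W}{d(y^2)}=\frac{3+2y^2}{4E(1-\Xi y)}-\frac3{2(1-y^2)}>0.
\]
As $y^2$ increases for $0<\psi<\pi$, so does $W$, and the integral of $W\cos\psi$ is negative. Since $Q(0)=-e^{i\phi}$, this proves (b).

For (c), the orbits in question differ by rotations, relabelings and time shifts, so the mean is the same for all. We have $b_j=-2E\,d|s_j|(X_\Ham)$. It is thus enough to prove that
\begin{equation}\label{nonconstant}
\text{on an orbit with }0<E<1/2,\text{ the three }|s_j|\text{ are not all constant.}
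\end{equation}
In a collinear configuration, the middle vortex has strictly the largest $|s_j|$. On the equator, the positions are proportional to $\cos(\gamma/2+2\pi j/3)$. The middle vortex is $j=-1$ at $\gamma=\gamma_0$ and $j=1$ at $\gamma=-\gamma_0$. This proves \eqref{nonconstant}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kalman}]
We use the standard duality criterion. The final state of a linear control system fails to be arbitrary if and only if some nonzero solution of the adjoint equation annihilates all the control vectors on $[0,T]$. Our coefficients are analytic in time, so it then annihilates them for all times. Controllability is thus a property of the whole orbit. It is also an open property, so it holds on any orbit which accumulates at an equilibrium where it holds. For a scalar complex equation $\dot\omega=\mathcal A\bar\omega+q\mathcal B$ with real control, failure implies that $\dot{\mathcal B}-\mathcal A\bar{\mathcal B}$ is parallel to $\mathcal B$, that is,
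\begin{equation}\label{failure}
\im(\dot{\mathcal B}/\mathcal B)=\im(\mathcal A\bar{\mathcal B}/\mathcal B)\qquad\text{whenever }\mathcal B\neq0.
\end{equation}

We start with (b). Let $K=\cot$ and $\zeta=\sin^2z$. On $\{w=0\}$ the free motion is $\dot z=i\overline{V(z)}$, and
\[
V=K(z)+K(2z)=\frac{3-4\zeta}{\sin2z},\qquad s_0=-\frac{6+\zeta}{3\zeta},\qquad s_{\pm1}=-\frac{15-8\zeta-4\zeta^2}{12\zeta(1-\zeta)}.
\]
The $s_j$ do not vanish for $|\zeta|\leq3/4$. The set $\{|\re z|\leq\pi/3,\ |\zeta|\leq3/4\}$ is a topological disc. We have $e^{2\Ham}=4|\zeta|^3|1-\zeta|$, so on its boundary $R\geq R_0$, with equality only at $z=\pm\pi/3$. These two points are also the only zeros of $V$ in the disc, that is, the only critical points of $\Ham|_{w=0}$. The statements about $\mathcal R$ follow. Moreover, an orbit in $\mathcal R$ either has $\pm\pi/3$ in its closure or is a closed curve. In the second case it surrounds the origin, by the maximum principle for $\Ham$, and so it meets the segment $(0,\pi/3)$. Using the symmetry $z\mapsto-z$, we only need to consider orbits through a real point $z\in(0,\pi/3]$.

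Take $q_{-1}=-q_1$. Then \eqref{linearized} splits into
\[
\frac{d\hat z}{dt}=i\,\overline{V'(z)\hat z}+iq_0\,\overline{K''(z)}\,\frac{s_0}{|s_0|},\qquad
\frac{d\hat w}{dt}=3i\,\overline{K'(z)\hat w}-3iq_1\,\overline{K''(z)}\,\frac{s_1}{|s_1|}.
\]
The control vectors are real multiples of $is_0/K''$ and $is_1/K''$. At a real point, where $\dot z=iV$, condition \eqref{failure} for the two equations reads respectively
\begin{equation}\label{twoconditions}
\Bigl(\frac{Vs_0}{K''}\Bigr)'=0,\qquad V\Bigl(\log\Bigl|\frac{s_1}{K''}\Bigr|\Bigr)'=-3K'.
\end{equation}
Neither holds for $0<\zeta\leq3/4$. For the first,
\[
\frac{Vs_0}{K''}=-\frac{(3-4\zeta)(6+\zeta)}{12(1-\zeta)},\qquad\text{with $\zeta$-derivative}\quad\frac{3+8\zeta-4\zeta^2}{12(1-\zeta)^2}>0.
\]
For the second, the right side is $3/\zeta$ and the left side is
\[
(3-4\zeta)\Bigl(\frac1{2\zeta}+\frac3{2(1-\zeta)}-\frac{8+8\zeta}{15-8\zeta-4\zeta^2}\Bigr)\leq\frac{(3-4\zeta)(1+2\zeta)}{2\zeta(1-\zeta)}<\frac3\zeta,
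\]
because $8\zeta^2-8\zeta+3>0$. This proves (b).

We turn to (a). At the equispaced shape, the variation of shape is $\hat w/z$, and the equation for $\hat w$ holds with $K=1/z$. The two sides of the second condition in \eqref{twoconditions} are now $3/(2z^2)$ and $3/z^2$. So controllability holds there with $q_0=0$. It follows on the whole level $E=1/2$, all of whose orbits tend to saddles.

Finally, let $0<E<1/2$. We work on the sphere of shapes, with the orbit around $(0,0)$, and we suppose that a nonzero adjoint solution annihilates the three $Y_j$. The functions $\Ham$ and $|s_j|$ are even in $y$, by complex conjugation. By \eqref{reduced}, at the point $(0,\gamma_0)$ the fields $X_\Ham$ and $Y_j$ are all multiples of $\partial_y$. The $Y_j$ are not all zero there. Indeed, on the equator $|s_j|=\sum_{k\neq j}|z_j-z_k|^{-2}$, so otherwise the three distances would be stationary in $\gamma$, whereas $|z_1-z_{-1}|=\sqrt6\,|\sin(\gamma/2)|$. The adjoint solution therefore annihilates $X_\Ham$ at this point, and is a nonzero multiple of $dE$ there. Since $dE$ itself solves the adjoint equation, this remains true along the orbit. Then all the $b_j$ vanish on the orbit, which contradicts \eqref{nonconstant}.
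\end{proof}

\end{document}
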